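\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{qu}{Question}

\newcommand{\m}{\mathbf{m}}
\newcommand{\al}{\boldsymbol{\alpha}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{Heilbronn's theorem for pairs of real numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given real numbers $\alpha_1,\alpha_2$ and $N\ge1$, we find a positive integer $n\le N$ such that $\alpha_1n^2$ and $\alpha_2n^2$ both lie within $O(N^{-0.2395})$ of an integer. This improves the exponent $1/6$ obtained by Schmidt in 1977. Square root cancellation in the relevant Weyl sums corresponds to the exponent $1/4$. We also show that two quadratic polynomials with suitably independent algebraic leading coefficients are jointly equidistributed modulo one at the same scale. The proofs rest on a counting theorem: if many of the Weyl sums are large, then the associated rational approximations lie on a single algebraic curve.
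\end{abstract}
\maketitle

\section{Introduction}\label{s1}

Write $\|x\|$ for the distance from $x$ to $\mathbb Z$. Heilbronn \cite{He} proved that
\begin{equation}\label{heil}
\min_{1\le n\le N}\|\alpha n^2\|\ll_\varepsilon N^{-\frac12+\varepsilon}
\end{equation}
uniformly in $\alpha\in\mathbb R$, and Zaharescu \cite{Za} raised the exponent to $4/7$. For the simultaneous problem, let $\theta(h)$ be the supremum of those $\theta$ for which
$$
\min_{1\le n\le N}\ \max_{1\le i\le h}\|\alpha_in^2\|\ll N^{-\theta}
$$
holds uniformly in $\alpha_1,\dots,\alpha_h\in\mathbb R$. A measure count gives $\theta(h)\le 1/h$. If all the Weyl sums that occur were of size $N^{1/2}$, Fourier analysis would give $\theta(h)\ge1/(2h)$. This is the natural extension of \eqref{heil}, and it is open for every $h\ge2$.

The case of two numbers was the first to be studied. Danicic \cite{Da} showed that $\theta(2)\ge1/8$, and Liu \cite{Li} that $\theta(2)\ge 1/7$. Schmidt \cite{S2} then proved $\theta(h)\ge1/(h^2+h)$; see also \cite{Ba}. Maynard \cite{Ma} found the correct order of magnitude $\theta(h)\gg1/h$, and Lau \cite{La} made the constant explicit. These last two results are designed for large $h$. As far as we know, Schmidt's bound $\theta(2)\ge1/6$ has not been improved. Put
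$$
\theta_0=\frac{\sqrt{141}-9}{12}=0.23952\ldots .
$$

\begin{thm}\label{t1}
Let $\varepsilon>0$. For all $\alpha_1,\alpha_2\in\mathbb R$ and all $N\ge1$,
$$
\min_{1\le n\le N}\max\big(\|\alpha_1n^2\|,\|\alpha_2n^2\|\big)\ll_\varepsilon N^{-\theta_0+\varepsilon}.
$$
\end{thm}

This closes about seven eighths of the gap between $1/6$ and $1/4$. We do not reach $1/4$, for a reason explained in \S\ref{s5}.

Under a mild Diophantine condition, the method allows lower order terms and counts the solutions. Let $\al=(\alpha_1,\alpha_2)$, and let $|\cdot|$ be the maximum norm on $\mathbb R^2$.

\begin{thm}\label{t2}
Suppose that
\begin{equation}\label{dio}
\|q\alpha_1\|\gg q^{-6/5}\quad(q\in\mathbb N),\qquad
\|\m\cdot\al\|\gg|\m|^{-3}\quad(\m\in\mathbb Z^2\setminus\{\mathbf 0\}).
\end{equation}
Let $f_1,f_2$ be real quadratic polynomials with leading coefficients $\alpha_1,\alpha_2$, and let $0<\theta<\theta_0$. Then, as $N\to\infty$,
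$$
\#\{1\le n\le N:\ \|f_1(n)\|\le N^{-\theta},\ \|f_2(n)\|\le N^{-\theta}\}\sim4N^{1-2\theta},
$$
uniformly in the other coefficients of $f_1$ and $f_2$.
\end{thm}

Condition \eqref{dio} holds for almost all $\al$. By the theorems of Roth \cite{Ro} and Schmidt \cite{S1}, it also holds when $\alpha_1,\alpha_2$ are algebraic and $1,\alpha_1,\alpha_2$ are linearly independent over $\mathbb Q$.

Both theorems follow from an inverse theorem for the Weyl sums
$$
S(\m):=\max_{\beta\in\mathbb R}\Big|\sum_{n\le N}e\big((\m\cdot\al)n^2+\beta n\big)\Big|,\qquad e(x)=e^{2\pi ix}.
$$

\begin{thm}\label{t3}
Let $1/5<\theta<\theta_0$ and $H=N^\theta$. There is an $\varepsilon=\varepsilon(\theta)>0$ such that, if $N$ is large in terms of $\theta$ and
\begin{equation}\label{large}
\sum_{0<|\m|\le H}S(\m)\ge N^{1-\varepsilon},
\end{equation}
then one of the following holds.
\begin{enumerate}[\rm(i)]
\item There are a primitive $\m\in\mathbb Z^2$ with $|\m|\le H$ and an integer $c$ such that
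$$
1\le c\le\Big(\frac H{|\m|}\Big)^2N^{\frac1{50}},\qquad\|c\,\m\cdot\al\|\le\frac H{|\m|}N^{-2+\frac1{50}}.
$$
\item For some $k\ge1$ there are binary forms $A$ and $B\ne0$ with integer coefficients, of degrees $k$ and $k-1$, such that the coefficients of $B$ have modulus at most $N$, and those of $A(\m)-(\m\cdot\al)B(\m)$ have modulus at most $(HN)^{-1}$.
\end{enumerate}
\end{thm}

A large value of $S(\m)$ forces $\m\cdot\al$ to be close to a fraction $a/c$, so we have to count such approximations. Let $X$ be large, and let
$$
1\le M\le X,\qquad 0<y<1,\qquad T=X^{1-y}.
$$
We call $(m_1,m_2,a,c)\in\mathbb Z^4$ an \emph{admissible point} if
$$
1\le m_2\le M,\qquad |m_1|\le m_2,\qquad 1\le c\le T,\qquad|a-c\,\m\cdot\al|\le TX^{-2},
$$
and we call $m_1/m_2$ its \emph{slope}. Put
$$
s_0(y):=2\sqrt{1+3y^2}-2.
$$

\begin{thm}\label{t4}
For each $\sigma\in(0,\frac12)$ there is a $d=d(\sigma)$ with the following property. Let $\sigma\le y\le1-\sigma$, let $X$ be large in terms of $\sigma$, and let $\mathcal P$ be a set of $R$ admissible points with distinct slopes. If
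$$
R\ge X^\sigma\max\big(1,\,M^2X^{-s_0(y)}\big),
$$
then the $R$ points $(m_1/m_2,\,a/(cm_2))$ all lie on one curve of degree at most $d$ which is defined and irreducible over $\mathbb Q$.
\end{thm}

The proof belongs to the determinant method of Bombieri and Pila \cite{BP}. Its use for points that are only close to a variety, with bihomogeneous auxiliary forms, follows Heath-Brown \cite{H1,H2}. The principle that a curve with many rational points has small coefficients was exploited by Ellenberg and Venkatesh \cite{EV} and by Walsh \cite{Wa}. We need a version of it for a norm that depends on $\al$. It shows that an auxiliary curve with many points keeps all other admissible points away from a long interval, much as a major arc does in Huxley's work \cite{Hu}. This allows us to replace the many local curves by one.

Theorem \ref{t4} is proved in \S\ref{s2}, together with a bound for the equation of the curve. We deduce Theorem \ref{t3} in \S\ref{s3}, and Theorems \ref{t1} and \ref{t2} in \S\ref{s4}. Some remaining problems are collected in \S\ref{s5}. Except in the proof of Theorem \ref{t2}, no implied constant depends on $\al$.

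\section{The proof of Theorem \ref{t4}}\label{s2}

By a \emph{form of bidegree $(k,l)$} we mean a real linear combination of the monomials
$$
m_1^{i_1}m_2^{i_2}a^jc^{l-j},\qquad i_1+i_2+j=k,\quad 0\le j\le l.
$$
These make up a vector space $V_{k,l}$. Every factor of a nonzero form is a form. An \emph{irreducible form} will mean a nonconstant form that is irreducible in $\mathbb Z[m_1,m_2,a,c]$. For $F\in V_{k,l}$ we have
$$
F(m_1,m_2,a,c)=m_2^kc^l\,F\Big(\frac{m_1}{m_2},1,\frac a{cm_2},1\Big),
$$
and $F(x,1,z,1)$ has degree at most $k$. If $F$ is irreducible and is not $\pm m_2$ or $\pm c$, then $F(x,1,z,1)$ is irreducible, and it divides $G(x,1,z,1)$ only when $F$ divides the form $G$. So B\'ezout's theorem gives the following fact.
\begin{enumerate}
\item[(B)] If $F\in V_{k,l}$ is irreducible and does not divide the integral form $G\in V_{K,L}$, then $F$ and $G$ vanish together at no more than $kK$ admissible points with distinct slopes.
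\end{enumerate}

Each $F\in V_{k,l}$ can be written uniquely as
\begin{equation}\label{expand}
F=\sum_{j=0}^lB_j(\m)\,(a-c\,\m\cdot\al)^j\,c^{l-j},
\end{equation}
where $B_j$ is a real binary form of degree $k-j$, and $B_j=0$ if $j>k$. For a compact interval $I$ of length $|I|>0$, put
\begin{equation}\label{norm}
\|F\|_I:=\sum_{j=0}^l\max_{x\in I}|p_j(x)|,\qquad p_j(x):=M^{k-j}T^lX^{-2j}B_j(x,1).
\end{equation}
This norm has three basic properties, in which the implied constants depend only on the bidegrees.
\begin{enumerate}
\item[(N1)] If $P$ is admissible and has slope in $I$, then $|F(P)|\le\|F\|_I$.
\item[(N2)] $\|FG\|_I\asymp\|F\|_I\|G\|_I$.
\item[(N3)] If $I\subset I'$, then $\|F\|_{I'}\ll(|I'|/|I|)^k\|F\|_I$.
\end{enumerate}
The first is immediate, and the third holds because $\deg p_j\le k$. For the second, note that the map $F\mapsto\sum_jp_j(x)z^j$ is multiplicative. After an affine change of variable taking $I$ to $[0,1]$, \eqref{norm} becomes a fixed norm on polynomials of bounded degree, and (N2) follows by compactness.

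We measure volume in $V_{K,L}$ so that the lattice of integral forms has covolume $1$. For $0\le L\le K$, the dimension of $V_{K,L}$ is $n(K,L)=\sum_{j=0}^L(K-j+1)$.

\begin{lem}\label{l1}
Let $0\le L\le K$ and $M^2|I|=X^t$. Then $\mathcal B_{K,L}:=\{G\in V_{K,L}:\|G\|_I<1\}$ has volume $\asymp_KX^{-\chi(K,L)}$, where
$$
\chi(K,L):=\sum_{j=0}^L(K-j+1)\Big((1-y)L-2j+\frac t2(K-j)\Big).
$$
\end{lem}

\begin{proof}
The map taking the coefficients of $G$ to those of $B_0,\dots,B_L$ in \eqref{expand} is triangular with determinant $1$. The polynomials of degree at most $r$ that are bounded by $b$ on $I$ form a set of volume $C_r\,(b|I|^{-r/2})^{r+1}$. We take $r=K-j$ and $b=M^{-r}T^{-L}X^{2j}$, and multiply over $j$.
\end{proof}

Both $n$ and $\chi$ are polynomials in $K$ and $L$. Their leading homogeneous parts are
$$
n_2=KL-\frac{L^2}2,\qquad\chi_3=\frac{L^3}6-yL^2\Big(K-\frac L2\Big)+\frac t6\big(K^3-(K-L)^3\big).
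$$
At $L=\lambda K$ one finds that $\partial_K\chi_3=n_2u_\lambda(t)$ and $(\partial_K+\partial_L)\chi_3=n_2w_\lambda(t)$, where
$$
u_\lambda(t):=t-\frac{2y\lambda}{2-\lambda},\qquad
w_\lambda(t):=\frac{t+(1+y)\lambda^2-4y\lambda}{\lambda(2-\lambda)}.
$$
For a form $F$ of bidegree $(k,l)$ with $l\le k$, we write
$$
\psi_{F,\lambda}(t):=(k-l)u_\lambda(t)+l\,w_\lambda(t).
$$
If $0<\lambda<1$, then $u_\lambda$ and $w_\lambda$ are affine functions of $t$ with derivative at least $1$. Hence $\psi_{F,\lambda}$ has derivative at least $k$.

Now let $\eta>0$, $\eta\le\lambda\le1-\eta$, $0\le t\le3$ and $L=\lfloor\lambda K\rfloor$, where $K$ is large in terms of $\eta$ and $k$. Euler's identity and Taylor's formula give, respectively,
\begin{align}
\frac{\chi(K,L)}{n(K,L)}&=\frac K3\big((1-\lambda)u_\lambda(t)+\lambda w_\lambda(t)\big)+O_\eta(1),\label{euler}\\
\frac{\chi(K,L)-\chi(K-k,L-l)}{n(K-k,L-l)}&=\psi_{F,\lambda}(t)+O_{\eta,k}(K^{-1}).\label{taylor}
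\end{align}

\begin{lem}\label{l2}
Given $d\ge1$ and $\eta>0$, there is an integer $K_0>d^2$ such that the following holds when $X$ is large in terms of $d$ and $\eta$. Let $F$ be an irreducible form of bidegree $(k,l)$, with $l\le k\le d$, which vanishes at $K_0$ admissible points with distinct slopes in $I\subset[-1,1]$. Let $M^2|I|=X^t$. Then
$$
\|F\|_I\le X^{\psi_{F,\lambda}(t)+\eta}\qquad(\eta\le\lambda\le1-\eta).
$$
\end{lem}

\begin{proof}
Distinct slopes differ by at least $M^{-2}$, so $0\le t\le3$. Choose $K=K(d,\eta)\ge d$ so large that, with $L=\lfloor\lambda K\rfloor$, we have $0\le L-l\le K-k$ and the error in \eqref{taylor} is at most $\eta/2$. Put $K_0=dK+1$.

Let $U=F\cdot V_{K-k,L-l}$, a subspace of $V_{K,L}$ of dimension $n'=n(K-k,L-l)$, and let $\pi:V_{K,L}\to V_{K,L}/U$ be the projection. By Gauss's lemma, the integral forms in $U$ are the products of $F$ with integral forms. We normalise volume on $U$ by this lattice, and on the quotient by the image of the integral forms. By (N2),
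$$
\vol(\mathcal B_{K,L}\cap U)\ll\|F\|_I^{-n'}\vol(\mathcal B_{K-k,L-l}).
$$
Among parallel sections of a symmetric convex body, the central one is the largest. So Lemma \ref{l1} gives
\begin{equation}\label{quot}
\vol(\pi\mathcal B_{K,L})\ge\frac{\vol(\mathcal B_{K,L})}{\vol(\mathcal B_{K,L}\cap U)}\gg\|F\|_I^{n'}X^{-\chi(K,L)+\chi(K-k,L-l)}.
\end{equation}

Suppose that $\pi\mathcal B_{K,L}$ contains a nonzero lattice point. Then there are an integral form $G\in V_{K,L}$, not divisible by $F$, and a real form $G'$ with $\|G-FG'\|_I<1$. At each of the $K_0$ given points, $G$ takes an integer value, which has modulus less than $1$ by (N1). Thus $G$ vanishes at all of them, contrary to (B).

By Minkowski's theorem, the left side of \eqref{quot} is therefore $O(1)$. We take $n'$-th roots and apply \eqref{taylor}.
\end{proof}

The next lemma combines the information from several intervals.

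\begin{lem}\label{l3}
Let $d,\eta,K_0,F,\lambda$ be as in Lemma \ref{l2}. Suppose that there are $g\ge1$ disjoint subintervals of $[-1,1]$, with lengths in $(\ell/2,\ell]$, each of which satisfies the hypothesis of that lemma. Then some interval $I_F\subset[-1,1]$ contains one of them, has length $|I_F|\gg g\ell$, and satisfies
$$
\|F\|_{I'}\ll X^{\psi_{F,\lambda}(t')+\eta}\qquad\text{whenever }I'\supset I_F\text{ and }X^{t'}=M^2\ell\,\frac{|I'|}{|I_F|}.
$$
The implied constants depend only on $d$.
\end{lem}

\begin{proof}
Let $M^2\ell=X^t$. By Lemma \ref{l2}, all $g$ intervals lie in the set
$$
\{x\in[-1,1]:\ |p_j(x)|\le X^{\psi_{F,\lambda}(t)+\eta}\text{ for }0\le j\le l\}.
$$
This set has $O_d(1)$ components, so one of them contains $\gg g$ of the intervals. We take this component for $I_F$. The bound follows from (N3), since $\psi_{F,\lambda}(t)+k(t'-t)\le\psi_{F,\lambda}(t')$.
\end{proof}

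Theorem \ref{t4} is contained in the following more precise statement.

\begin{lem}\label{l4}
Under the hypotheses of Theorem \ref{t4}, write $M^2/R=X^s$. Then there is an irreducible form $F$ of bidegree $(k,l)$, with $1\le l\le k\le d(\sigma)$, which vanishes on $\mathcal P$. It satisfies $\|F\|_{[-1,1]}<1$ and
\begin{equation}\label{global}
\|F\|_{[-1,1]}\le X^{\psi_{F,\lambda}(s)+\sigma/2}\qquad(\sigma/2\le\lambda\le1-\sigma/2).
\end{equation}
\end{lem}

\begin{proof}
All implied constants depend only on $\sigma$. By hypothesis, $s\le s_0(y)-\sigma$. Put
$$
\lambda_1=\frac{1+3y-\sqrt{1+3y^2}}{1+y}.
$$
This is a root of $(1+y)\lambda^2-(2+6y)\lambda+6y$, and substitution shows that $u_{\lambda_1}$ and $w_{\lambda_1}$ both vanish at $s_0(y)$. Hence
\begin{equation}\label{neg}
u_{\lambda_1}(t)\le-\sigma/2,\qquad w_{\lambda_1}(t)\le-\sigma/2\qquad(t\le s+\sigma/2).
\end{equation}
We have $0<\lambda_1<1$ for $0<y<1$. So we can fix $\eta=\eta(\sigma)\le\sigma/4$ with $\eta\le\lambda_1\le1-\eta$. By \eqref{euler} and \eqref{neg}, we can then fix $d=d(\sigma)$ such that
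\begin{equation}\label{first}
\chi(d,\lfloor\lambda_1d\rfloor)\le-n(d,\lfloor\lambda_1d\rfloor)\qquad(0\le t\le s+\sigma/2).
\end{equation}
Finally, let $K_0=K_0(d,\eta)$ be given by Lemma \ref{l2}.

Order $\mathcal P$ by slope and cut it into $\lfloor R/K_0\rfloor$ blocks of $K_0$ consecutive points, leaving fewer than $K_0$ over. The slopes of each block span an interval of length at least $M^{-2}$. These intervals are disjoint, so at least half of them have length $O(1/R)$. Hence there are an $\ell\ll1/R$ and a family $\mathcal G$ of $\gg R/\log X$ blocks whose intervals have lengths in $(\ell/2,\ell]$.

Let $I$ be the interval of a block in $\mathcal G$. Then $M^2|I|\ll X^s$, so \eqref{first} applies. By Lemma \ref{l1} and Minkowski's theorem, there is a nonzero integral form $G$ of bidegree $(d,\lfloor\lambda_1d\rfloor)$ with $\|G\|_I\ll X^{-1}$. By (N2), some irreducible form $F$ dividing $G$ has $\|F\|_I<1$. By (N1), $F$ vanishes on the whole block. Let $(k,l)$ be its bidegree. If $l=0$, then $F$ vanishes at no more than $d$ slopes. If $l>k$, then $c$ divides $F$, so $F=\pm c$, which vanishes at no admissible point. Therefore $1\le l\le k\le d$.

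We have now attached a form $F$ to each block in $\mathcal G$. Identify $F$ with $-F$, and let $g_F$ be the number of blocks attached to $F$. As $K_0>d^2$, (B) shows that none of these forms vanishes on a whole block attached to another.

For each such $F$, take the interval $I_F$ from Lemma \ref{l3} with $\lambda=\lambda_1$. Let $I_F'$ be its dilate about its centre by the factor $X^{\sigma/2}/(R\ell)$, which exceeds $3$ for large $X$. This corresponds to $t'=s+\sigma/2$. By \eqref{neg},
$$
\|F\|_{I_F'}\ll X^{-\sigma/2+\eta},\qquad|I_F'|\gg g_FX^{\sigma/2}/R.
$$
In particular $\|F\|_{I_F'}<1$, so $F$ vanishes at every admissible point with slope in $I_F'$.

Let $I_F''\supset I_F$ be the middle third of $I_F'$. These middle thirds are pairwise disjoint. Indeed, suppose that $I_{F_1}''$ meets $I_{F_2}''$ and is at least as long. Then $I_{F_2}\subset I_{F_1}'$, so $F_1$ vanishes on a block attached to $F_2$, and $F_1=\pm F_2$. Their total length is $\gg X^{\sigma/2}/\log X$ and their centres lie in $[-1,1]$, so one of them has length greater than $2$. For the corresponding $F$ we have $[-1,1]\subset I_F'$. Thus $\|F\|_{[-1,1]}<1$, and $F$ vanishes on all of $\mathcal P$.

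It remains to prove \eqref{global}. Apply Lemma \ref{l3} to this $F$ once more, now with all the blocks of $\mathcal G$, the given $\lambda$, and $I'=[-1,1]$. Then $X^{t'}\ll X^s\log X$, whence
$$
\|F\|_{[-1,1]}\ll X^{\psi_{F,\lambda}(s)+\eta}(\log X)^{O(1)}.
$$
As $\eta\le\sigma/4$, this suffices.
\end{proof}

\section{The proof of Theorem \ref{t3}}\label{s3}

We use Weyl's inequality in the following familiar form.

\begin{lem}\label{l5}
Let $\varepsilon>0$, let $N$ be large in terms of $\varepsilon$, and let $1\le J,T\le N$. If
$$
\sum_{1\le j\le2J}S(j\m)\ge JN^{1+\varepsilon}T^{-1/2},
$$
then there are coprime integers $a,c$ with $1\le c\le T$ and $|a-c\,\m\cdot\al|\le T/(JN^2)$.
\end{lem}

\begin{proof}
Put $\gamma=\m\cdot\al$. By Dirichlet's theorem there are coprime $a,c$ with $1\le c\le JN^2/T$ and $|a-c\gamma|\le T/(JN^2)$. Since $|\gamma-a/c|\le c^{-2}$, we have the standard bound
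$$
\sum_{v\le V}\min\big(N,\|v\gamma\|^{-1}\big)\ll(V/c+1)(N+c\log c);
$$
see \cite[Chapter 3]{Ba}. Weyl differencing and the divisor bound now give
$$
\sum_{j\le2J}S(j\m)^2\ll JN+N^{\varepsilon/2}\sum_{v\le4JN}\min\big(N,\|v\gamma\|^{-1}\big)\ll N^\varepsilon\Big(\frac{JN^2}c+JN+c\Big).
$$
If $c>T$, this is $O(JN^{2+\varepsilon}/T)$. By Cauchy's inequality, that contradicts the hypothesis.
\end{proof}

Put $\sigma=\min(\theta_0-\theta,\frac1{300})$ and $\varepsilon=\sigma/4$, and assume \eqref{large}. We have $S(-\m)=S(\m)$, and the theorem is symmetric in the two coordinates. So we may assume that the vectors with $|m_1|\le m_2$ supply at least a quarter of the sum in \eqref{large}.

Write each of them as $j\m$, where $j\ge1$, $\m$ is primitive, and $M/2<m_2\le M$ for some $M\ge1$ of the form $2^{-i}H$ with $i\ge0$. Then $j\le2J$, where $J=H/M$. We also divide the values of $\sum_{j\le2J}S(j\m)$, which lie between $1$ and $N^2$, into dyadic ranges. In this way we find one value of $M$, and $R\ge1$ primitive vectors $\m$ with $|m_1|\le m_2\le M$, each satisfying
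$$
\sum_{j\le2J}S(j\m)\ge N^{1-2\varepsilon}/R.
$$
Set
\begin{equation}\label{TX}
T=N^{6\varepsilon}J^2R^2,\qquad X=NJ^{1/2}.
\end{equation}
Since $R\le3M^2$, we have $T\le9N^{6\varepsilon}H^4\le N$. By Lemma \ref{l5}, our vectors extend to a set $\mathcal P$ of $R$ admissible points with distinct slopes and with $(a,c)=1$.

If $R\le N^{1/200}$, then $T\le J^2N^{1/50}$. As $J\le H/|\m|$, any point of $\mathcal P$ then gives (i). From now on we assume that $R>N^{1/200}$, and we prove (ii). Write
$$
T=X^{1-y},\qquad M^2/R=X^s,\qquad M=X^\mu,\qquad J=X^\iota.
$$
Since $N\le X\le N^{9/8}$, we have $R\ge X^\sigma$ and $y\le1-\sigma$. Also $0\le\iota\le\frac14$ and $N=X^{1-\iota/2}$, so that
\begin{equation}\label{mu}
\mu=\theta\Big(1-\frac\iota2\Big)-\iota\ge\frac15-\frac98\iota.
\end{equation}
By \eqref{TX} we have $T(M^2/R)^2=N^{4\theta+6\varepsilon}J^{-2}$, and hence $1-y+2s\le4\theta+6\varepsilon-2\iota$. It follows that
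\begin{equation}\label{sbound}
s\le s_*-\iota-\sigma,\qquad\text{where}\quad s_*:=\frac{y-y_0}2,\quad y_0:=1-4\theta_0=4-\sqrt{47/3}.
\end{equation}
Here $y_0>\frac1{25}$. As $X^s\ge\frac13$, \eqref{sbound} also shows that $y\ge y_0>\sigma$ for large $N$. By Cauchy's inequality,
\begin{equation}\label{cs}
\sqrt{47/3}+y\le\Big(\frac{47}3+\frac13\Big)^{1/2}(1+3y^2)^{1/2}=4\sqrt{1+3y^2},
\end{equation}
which says precisely that $s_*\le s_0(y)$. Thus Lemma \ref{l4} applies. Let $F$ be the form it provides, of bidegree $(k,l)$, and put $\rho=\|F\|_{[-1,1]}$.

We use \eqref{global} with $\lambda=(10y+1)/11$, which lies in $[\sigma/2,1-\sigma/2]$. Since $\lambda\ge y$, we have $u_\lambda(s_*)\le y/2-y^2\le\frac1{16}$. Moreover,
\begin{align*}
\lambda(2-\lambda)\Big(w_\lambda(s_*)+y-\frac1{10}\Big)
&=s_*+\frac{11}{10}\lambda^2-2\Big(y+\frac1{10}\Big)\lambda\\
&\le\frac y2-\frac1{50}-\frac{10}{11}\Big(y+\frac1{10}\Big)^2
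=-\frac{10}{11}\Big(y-\frac7{40}\Big)^2-\frac1{800},
\end{align*}
which is negative. Write $u=u_\lambda(s)$ and $w=w_\lambda(s)$. By \eqref{sbound},
$$
u\le\frac1{16}-\iota-\sigma,\qquad w+y\le\frac1{10}-\iota-\sigma.
$$
Comparing with \eqref{mu}, we obtain
\begin{equation}\label{three}
u\le\mu-\sigma,\qquad w+y\le\frac\mu2-\sigma,\qquad u+w+y+\frac\iota2\le\mu-2\sigma,
\end{equation}
while \eqref{global} reads
\begin{equation}\label{rho}
\rho\le X^{(k-l)u+lw+\sigma/2}.
\end{equation}

\medskip
\emph{Case 1: $l\ge2$.} Let $D(\m)$ be the discriminant of $F$, regarded as a binary form in $a$ and $c$. It has integer coefficients, and it is nonzero because $F$ is irreducible over $\mathbb Q(m_1,m_2)$. The substitution $a\mapsto a-c\,\m\cdot\al$ has determinant $1$, so $D$ may be computed from \eqref{expand}. It is therefore a fixed linear combination of products $B_{j_1}\cdots B_{j_{2l-2}}$ with $j_1+\dots+j_{2l-2}=l(l-1)$.

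In particular, $D$ is homogeneous of degree $(2l-2)(k-l/2)$. For $|x|\le1$ we have $|B_j(Mx,M)|\le\rho T^{-l}X^{2j}$ by \eqref{norm}. Hence
$$
M^{(2l-2)(k-l/2)}\ll\max_{|x|\le1}|D(Mx,M)|\ll\big(\rho T^{-l}X^l\big)^{2l-2},
$$
that is, $\rho\gg X^{(k-l/2)\mu-ly}$. On the other hand, \eqref{rho} and the first two inequalities in \eqref{three} give $\rho\le X^{(k-l/2)\mu-ly-\sigma}$. So this case does not occur for large $N$.

\medskip
\emph{Case 2: $l=1$ and $k\ge2$.} Write
$$
F=A(\m)c-B(\m)a=E(\m)c-B(\m)(a-c\,\m\cdot\al),\qquad E:=A-(\m\cdot\al)B.
$$
Here $B\ne0$, since $F$ is irreducible. Let $|B|$ and $|E|$ denote the largest moduli of the coefficients. By \eqref{norm},
$$
|B|\ll\rho X^{1+y}M^{1-k},\qquad|E|\ll\rho X^{y-1}M^{-k}.
$$
From \eqref{rho} and the first and third inequalities in \eqref{three}, we have $\rho X^yJ^{1/2}\le M^{k-1}X^{-\sigma}$. Since $X=NJ^{1/2}$ and $JM=H$, it follows that
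$$
|B|\ll NX^{-\sigma},\qquad|E|\ll(HN)^{-1}X^{-\sigma}.
$$
This gives (ii).

\medskip
\emph{Case 3: $k=l=1$.} Up to sign, $F=(\mathbf p\cdot\m)c-qa$ with $q\ge1$ and $(p_1,p_2,q)=1$. From $\rho<1$ we get $q\le X^2$. Put $\bxi=q\al-\mathbf p$.

At a point of $\mathcal P$, the reduced fraction $a/c$ equals $\mathbf p\cdot\m/q$. So $g=q/c$ is an integer, and
\begin{equation}\label{lattice}
g\mid\mathbf p\cdot\m,\qquad|\m|\le M,\qquad|\m\cdot\bxi|=g\,|a-c\,\m\cdot\al|\le gTX^{-2}.
\end{equation}
By the divisor bound, one value of $g$ occurs for $R_1\ge RN^{-\varepsilon}\ge2$ of the points. The first condition in \eqref{lattice} defines a lattice of determinant $g$, and the other two define a convex region containing the origin. Our $R_1$ vectors $\m$, taken in order of slope, form with the origin $R_1-1$ non-overlapping triangles in this region, each of area at least $g/2$. Estimating the area of the region in two ways, we find that
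$$
R_1g\ll M^2,\qquad R_1g\,|\bxi|\ll MgTX^{-2}.
$$
Now $TM^2/R=N^{6\varepsilon}H^2R\ll N^{4\theta+6\varepsilon}$, and $MX^2=HN^2$. Therefore
$$
q\le gT\ll N^{4\theta+7\varepsilon},\qquad|\bxi|\ll\frac{N^{4\theta+7\varepsilon}}{HN^2}.
$$
Since $4\theta+7\varepsilon<1$, (ii) holds with $A=\mathbf p\cdot\m$ and $B=q$. This proves Theorem \ref{t3}.

\section{The proofs of Theorems \ref{t1} and \ref{t2}}\label{s4}

Fix $0<\theta_1<\theta_0$, and choose $\theta$ with $\max(\theta_1,\frac15)<\theta<\theta_0$. Put $H_1=N^{\theta_1}$ and $H=N^\theta$. We may assume that $N$ is large. Let $\mathbf f=(f_1,f_2)$, where $f_i(n)-\alpha_in^2$ is a polynomial of degree at most $1$, and let $\phi$ be a fixed smooth function of compact support on $\mathbb R^2$. Poisson summation and the rapid decay of $\hat\phi$ give
\begin{equation}\label{poisson}
H_1^2\sum_{n\le N}\sum_{\mathbf v\in\mathbb Z^2}\phi\big(H_1(\mathbf f(n)+\mathbf v)\big)
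=\hat\phi(\mathbf 0)N+O\Big(1+\sum_{0<|\m|\le H}S(\m)\Big).
\end{equation}
We also note that $H^2N^{1/50}\le N^{1/2}$.

\begin{proof}[Proof of Theorem \ref{t1}]
It suffices to find $n\le N$ with $\|\alpha_in^2\|\ll H_1^{-1}$ for $i=1,2$. If \eqref{large} fails, this follows from \eqref{poisson} with $\mathbf f(n)=n^2\al$ and any $\phi$ with $\hat\phi(\mathbf 0)>0$. So we may assume that (i) or (ii) of Theorem \ref{t3} holds.

Suppose that (ii) holds. Order the monomials of $B$ by increasing degree in $m_2$. Let $b_0$ be the first nonzero coefficient, and let $b_1$ be the coefficient of the next monomial, or $0$ if there is none. Then $b_0\alpha_1$ and $b_1\alpha_1+b_0\alpha_2$ are coefficients of $(\m\cdot\al)B(\m)$, so
\begin{equation}\label{b}
\|b_0\alpha_1\|\le(HN)^{-1},\qquad\|b_1\alpha_1+b_0\alpha_2\|\le(HN)^{-1}.
\end{equation}
We have $|b_0|,|b_1|\le N$ and
$$
b_0^2\alpha_1=b_0(b_0\alpha_1),\qquad b_0^2\alpha_2=b_0(b_1\alpha_1+b_0\alpha_2)-b_1(b_0\alpha_1).
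$$
Hence $n=|b_0|$ satisfies $\|\alpha_in^2\|\le2/H$ for $i=1,2$.

Suppose that (i) holds. Here we reduce to one dimension, as in \cite{S2}. Put $Q=(H/|\m|)^2N^{1/50}$, so that $c\le Q\le N^{1/2}$. By changing one coordinate of $\al$, we obtain $\al^*$ with $c\,\m\cdot\al^*\in\mathbb Z$ and
$$
|\al-\al^*|=\frac{\|c\,\m\cdot\al\|}{c|\m|}\le\frac Q{cHN^2}.
$$
Extend $\m$ to a basis $\m,\m'$ of $\mathbb Z^2$. By \eqref{heil}, there is a positive integer $r\le N/Q$ with
$$
\|r^2c^2\,\m'\cdot\al^*\|\ll Q^{1/2}N^{-\frac12+\frac1{100}}=\frac H{|\m|}N^{-\frac12+\frac1{50}}\le\frac1{H|\m|}.
$$
Take $n=cr\le N$. The basis dual to $\m,\m'$ is integral, and its second vector is $\pm(-m_2,m_1)$. We expand $n^2\al^*$ in this dual basis. Its first coordinate $n^2\,\m\cdot\al^*$ is an integer, so $n^2\al^*$ lies within $O(1/H)$ of $\mathbb Z^2$. Finally,
$$
n^2|\al-\al^*|\le\frac{cr^2Q}{HN^2}\le\frac1H.
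$$
Thus $\|\alpha_in^2\|\ll1/H$ for $i=1,2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $\theta_1$ be the exponent in the statement. In case (i) of Theorem \ref{t3}, the nonzero vector $c\m$ satisfies $|c\m|\le H^2N^{1/50}\le N^{1/2}$ and $\|c\,\m\cdot\al\|\le N^{-17/10}$. In case (ii), \eqref{b} provides an integer $q$ with $1\le q\le N$ and $\|q\alpha_1\|\le N^{-1-\theta}$, where $\theta>1/5$. For large $N$, both conclusions contradict \eqref{dio}.

Hence \eqref{large} fails, and the right side of \eqref{poisson} is $\hat\phi(\mathbf 0)N+O(N^{1-\varepsilon})$, uniformly in the lower coefficients of $f_1$ and $f_2$. The theorem follows on approximating the indicator function of $[-1,1]^2$ from above and below by functions $\phi$.
\end{proof}

\section{Further comments and questions}\label{s5}

The value of $\theta_0$ is determined by \eqref{cs}, where equality holds at $y=1/\sqrt{141}$. To approach the exponent $1/4$ along these lines, one would first need Theorem \ref{t4} with $y/2$ in place of $s_0(y)$. We do have $s_0(y)\ge y/2$ for $y\ge8/47$, but $s_0(y)\sim3y^2$ as $y\to0$. The loss therefore comes from Weyl sums that exceed $N^{1/2}$ by only a small power of $N$. For a random $\al$ one expects about $M^2X^{-2y}$ admissible points, so there may well be room for improvement.

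\begin{qu}
Does Theorem \ref{t4} remain true when $s_0(y)$ is replaced by $y/2$?
\end{qu}

Our argument uses the fact that the slopes lie on a line, so that two auxiliary curves share only boundedly many points. For $h\ge3$ the large Weyl sums could gather on subvarieties of positive dimension, and we do not know how to treat these.

\begin{qu}
Is $\theta(h)\ge1/(2h)$ for every $h\ge2$?
\end{qu}

In Case 1 of \S\ref{s3} we also used that $m_1$ and $m_2$ have the same range. The proof does not cover unequal tolerances for the two numbers.

\begin{qu}
Let $\delta_1,\delta_2\in(0,1]$ satisfy $\delta_1\delta_2\ge N^{-2\theta_0+\varepsilon}$, with $N$ large in terms of $\varepsilon$. Must there be a positive integer $n\le N$ with $\|\alpha_1n^2\|\le\delta_1$ and $\|\alpha_2n^2\|\le\delta_2$?
\end{qu}

\end{document}
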